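\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\newcommand{\su}{\mathrm{SU}_2}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\title{Semi-classical asymptotics of pairings of TQFT vectors\\ for arbitrary colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We describe the large level behavior of the pairings of the $\su$ TQFT basis vectors attached to two pants decompositions, for all admissible colorings. Up to an explicit trigonometric factor, these pairings are finite-dimensional oscillatory integrals with analytic phases, uniformly on the closed moment polytopes. The same holds for any colored trivalent graph in a closed 3-manifold. This gives a complete asymptotic expansion along every rational ray of colorings, with no hypothesis on the intersection of the Lagrangians. At transverse intersections we extend Detcherry's formula to all orders and to all pants decompositions, and we remove its undetermined sequence of phases.
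\end{abstract}

\section{Introduction}

The $\su$ topological quantum field theory of Witten and Reshetikhin--Turaev, which we use in the skein-theoretic form of \cite{BHMV}, attaches a sequence of Hermitian spaces $V_r(\Sigma)$ to a closed oriented surface $\Sigma$ of genus $g\ge2$. Two pants decompositions $\cC$ and $\cD$ give two orthonormal bases $(\varphi_\alpha)$ and $(\psi_\beta)$. They also give two moment maps $x$ and $y$, from the moduli space $\cM(\Sigma)$ of $\su$ representations onto polytopes of dimension $n=3g-3$. One expects the pairing $\langle\varphi_\alpha,\psi_\beta\rangle$ to be governed by the intersection of the fibers $\{x=\alpha/r\}$ and $\{y=\beta/r\}$.

Detcherry \cite{D18} computed the leading term of this pairing as a sum over intersection points. His theorem assumes that the dual graphs are planar, and that $(\alpha/r,\beta/r)$ stays in a compact set of generic interior values, where the two fibers are transverse tori. The formula contains an undetermined sequence $u_r$ of complex numbers of modulus one. It leaves out the caustics, and also the whole boundary of the polytopes, where the fibers degenerate and may meet the singular locus of $\cM(\Sigma)$.

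The goal of this paper is to treat all colorings. A pairing is the invariant $Z_r(M,\Gamma,c)$ of a closed 3-manifold containing a normalized colored graph, namely the two dual graphs colored by $c=(\alpha,\beta)$. We work with an arbitrary banded trivalent graph $\Gamma$ in an arbitrary closed oriented $M$. Our main result, Theorem \ref{main}, splits the pairs $(r,c)$ into finitely many explicit classes and gives on each of them
\begin{equation}\label{i1}
Z_r(M,\Gamma,c)=w_r(c)\sum_j r^{k_j}\int e^{ir\Phi_j(c/r,t)}a_j(c/r,t,r)\,dt+O(r^{-\infty}),
\end{equation}
\emph{uniformly over all admissible colorings}. The sum is finite, and $w_r(c)$ is an explicit product which does not depend on the embedding of $\Gamma$. The phases are real analytic. Their critical points give representations of $\pi_1(M\setminus\Gamma)$ with the prescribed meridian holonomies, and their critical values are Chern--Simons actions.

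As a consequence (Theorem \ref{rays}), along any rational ray of colorings $c=rx+b$ there is a complete expansion
\begin{equation}\label{i2}
Z_r(M,\Gamma,rx+b)\sim\sum_{S}e^{irS}\sum_{k\ge k_0}\sum_{l=0}^{l_0}a_{S,k,l}\,r^{-k/N_0}(\log r)^l ,
\end{equation}
whose coefficients depend on $r$ only modulo an integer $N_0$. The point $x$ may lie on any face of the polytope, down to the trivial coloring. The representations may be reducible, non-isolated or degenerate.

At transverse interior points the result is more explicit. For any two pants decompositions, Theorem \ref{interior} gives
\begin{equation}\label{i3}
\langle\varphi_\alpha,\psi_\beta\rangle\sim u\,\varepsilon(\alpha)\varepsilon(\beta)\,\frac{2^{2g-3}}{(2\pi r)^{n/2}}\sum_{z}\frac{e^{irS(z)+i\pi m(z)/4}}{|\det(\{x_e,y_f\}(z))|^{1/2}}\Big(1+\sum_{k\ge1}\frac{a_k(z)}{r^k}\Big),
\end{equation}
where $z$ runs over the intersection points. The signs $\varepsilon$ are explicit and are trivial for planar graphs. The number $u$ is now a constant, independent of the level and of the colorings. For matrix coefficients of quantum representations in genus at least $3$ it equals $1$. For boundary colorings we do not identify the coefficients of \eqref{i2} with torsions, and we do not decide which of them vanish.

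The study of pairings through the microlocal analysis of curve operators is due to March\'e and Paul \cite{MP} for two small surfaces, and to Detcherry \cite{D16,D18} in general. Taylor and Woodward \cite{TW} had earlier obtained the asymptotics of quantum $6j$-symbols, and Charles and March\'e \cite{CM} developed a microlocal approach to knot states. In the geometric version of the theory, on smooth moduli spaces, Charles \cite{Cha} showed that mapping classes act by Fourier integral operators. Andersen and Petersen \cite{AP} used degenerate oscillatory integrals to obtain expansions for mapping tori. Expansions for links with large colors were conjectured in \cite{AHJMM}, and proved there for natural links in finite order mapping tori. Formula \eqref{i2} contains the $\su$ case of that conjecture, in the weaker form that allows logarithms.

Our proof uses pants decompositions as an atlas, in the spirit of a suggestion made in \cite{DLS}. A change of chart is a Fourier integral operator up to a scalar, which we control because the mapping class group is perfect. We never do analysis at a singular point. Instead, three exact identities of the TQFT move the problem away from the singularities. A connected sum removes reducible representations, a doubling of link components removes central holonomies, and a summable $6j$-symbol removes the vertices of the graph.

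\section{Overview of the moduli space and of the Chern--Simons action}

\subsection{Action-angle coordinates}

Let $\cM^{irr}\subset\cM(\Sigma)$ be the manifold of irreducible representations, with its symplectic form $\omega$ normalized as in \cite{D18}. Put $f_\gamma(\rho)=-\tr\rho(\gamma)$. The functions $f_\gamma$ of simple closed curves generate the ring of regular functions on the $\mathrm{SL}_2(\mathbb C)$ character variety. They therefore separate points, and their differentials span the cotangent spaces of $\cM^{irr}$.

For a pants decomposition $\cC=(C_e)_{e\in E}$, set $x_e(\rho)=\frac1\pi\arccos(\frac12\tr\rho(C_e))$. The image of $x$ is the polytope $P$ defined, at each vertex of the dual graph, by the triangle inequalities and by $x_{e_1}+x_{e_2}+x_{e_3}\le2$. The dense open set $U_\cC=x^{-1}(\mathring P)$ consists of the representations that are irreducible on every pair of pants. Let $\Upsilon\subset\Z^E$ be the lattice of vectors with even sum at each vertex, and let $\T=\R^E/2\pi\Upsilon^*$. This torus has volume $(2\pi)^n2^{3-2g}$. By \cite{Gol,JW}, the twist flows give coordinates
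\[
(x,\theta):U_\cC\simeq\mathring P\times\T,\qquad \omega=\sum dx_e\wedge d\theta_e .
\]
The next lemma is a version of the codimension estimate of \cite{D18}.

\begin{lemma}\label{codim}
If no curve of $\cC$ is separating, the closed semi-algebraic set $\cM^{irr}\setminus U_\cC$ has codimension at least $2$.
\end{lemma}
\begin{proof}
A representation with $\rho(C_e)=\pm1$ is given by one element of $\su$ and a representation of a surface group of genus $g-1$. Up to conjugation, the irreducible ones form a set of dimension at most $6g-9$ if $g\ge3$, and at most $4$ if $g=2$.

Where no $\rho(C_e)$ is central, the $x_e$ are smooth and generate a torus action. A point outside $U_\cC$ is then an extremum of one of the linear forms defining $P$, so it is fixed by the corresponding circle. The fixed set of a nontrivial circle action has codimension at least $2$.
\end{proof}

We also use the following special case of \cite[Theorem 1.2]{DLS}. Here $\cC_0$ is a pants decomposition of sausage type, whose dual graph is planar.

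\begin{theo}[\cite{DLS}]\label{cover}
Every representation with dense image in $\su$ belongs to $U_{f\cC_0}$ for some mapping class $f$.
\end{theo}

\subsection{The Chern--Simons action}\label{sec:cs}

For a connection $A$ on an oriented 3-manifold $X$, let $\CS_X(A)=\frac1{4\pi}\int_X\tr(A\wedge dA+\frac23A^3)$. We recall the properties of the Chern--Simons line bundle $\cL$ from \cite{RSW,Fr,JW}. Orientation conventions are chosen so that its curvature is $\omega/i$. The opposite choice would change the sign of all actions.
\begin{itemize}
\item[-] The mapping class group acts on $\cL$, preserving its metric and its connection.
\item[-] On $U_\cC$ there is a unit section $s_\cC$, unique up to a constant, with $\nabla s_\cC=-i\,x\cdot d\theta\otimes s_\cC$.
\item[-] A handlebody $H$ bounded by $\Sigma$ determines, equivariantly, a flat unit section $s_H$ over the Lagrangian $\Lambda_H\subset\cM^{irr}$ of representations that extend to $H$.
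\item[-] A path of flat connections from $\Lambda_{H'}$ to $\Lambda_H$ defines a connection $\tilde A$ on the closed manifold $H'\cup(\Sigma\times[0,1])\cup-H$, flat on the handlebodies. Parallel transport along the path sends $s_{H'}$ to $e^{i\CS(\tilde A)}s_H$.
\end{itemize}

Let $L=L_1\cup\dots\cup L_m$ be a framed link in a closed manifold $M$, with exterior $X$. Let $\mu,\lambda\in\R/\Z$ be meridian and longitude coordinates on each boundary torus, and put $\sigma=\mathrm{diag}(i,-i)$. A flat connection on $X$ has \emph{type} $x\in\R^m$ if, near the $j$-th torus,
\[
A=\sigma(\pi x_j\,d\mu+\ell_j\,d\lambda)\qquad\text{for some }\ell_j\in\R .
\]
Its \emph{action} is
\[
S(A)=\CS_X(A)+\tfrac12\sum_j x_j\ell_j\in\R/2\pi\Z .
\]
We write $\cS(M,L,x)$ for the set of these actions. It does not change when some $x_j$ changes sign, as one sees by conjugating $\sigma$ to $-\sigma$ near one torus.

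We define the \emph{double} $(M',L')$ of $(M,L)$ as follows. Let $Y$ be a pair of pants with boundary curves $\partial_0,\partial_1,\partial_2$. Glue a copy of $Y\times S^1$ to each boundary torus of $X$, so that $\partial_0$ is the longitude and $S^1$ is the meridian. Fill the two new tori so that $S^1$ is again the meridian, and frame their cores by $\partial_1$ and $\partial_2$. Then $M'$ is the connected sum of $M$ with $m$ copies of $S^1\times S^2$. Each $L_j$ is replaced by two knots that cross the $j$-th sphere once.

\begin{lemma}\label{double}
We have $\cS(M',L',(x,x))\subset\cS(M,L,x)$.
\end{lemma}
\begin{proof}
Let $A'$ have type $(x,x)$. We consider one piece $Y\times S^1$ and drop the index $j$. The frames in which the holonomy of $S^1$ is the given diagonal matrix form a flat bundle over $Y$. Its structure group is the centralizer of $e^{\pi x\sigma}$, which is connected. So the frames given over $\partial_1\cup\partial_2$ extend to $Y$, and we transport them along $S^1$.

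This gives a gauge transformation, trivial near the two new tori, after which $A'=k^{-1}Bk+k^{-1}dk$ with $k=e^{\pi x\mu\sigma}$. Here $B$ is a flat connection on $Y$ commuting with $e^{\pi x\sigma}$, and we can arrange that $B=\ell_i\sigma\,d\lambda$ near $\partial_i$ for $i=0,1,2$. The gauge transformation extends over $X$ because $\su$ is $2$-connected, and it preserves the action. By Stokes' formula,
\[
\CS_{Y\times S^1}(A')=\frac x4\int\tr(\sigma\,dB)\wedge d\mu=\frac x2(\ell_0-\ell_1-\ell_2).
\]
Hence $A'|_X$ has type $x$ and $S(A')=S(A'|_X)$.
\end{proof}

\section{TQFT and microlocal analysis}

A quantity is \emph{negligible} if it is $O(r^{-\infty})$, uniformly in all parameters. A \emph{symbol} is a smooth function with an expansion $\sum_{k\ge0}a_kr^{-k}$ valid with all derivatives. It is \emph{elliptic} if $a_0$ does not vanish. We use the standard semi-classical calculus with $h=1/r$, for which we refer to \cite{GS,Zw}.

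\subsection{TQFT spaces and curve operators}

We take the Kauffman bracket at $\zeta_r=-e^{i\pi/2r}$, and we put $[k]=\sin(\pi k/r)/\sin(\pi/r)$ and $\eta=Z_r(S^3)=\sqrt{2/r}\,\sin(\pi/r)$. The color $c\in\{1,\dots,r-1\}$ stands for the Jones--Wenzl idempotent on $c-1$ strands. Gluing formulas hold up to fixed powers of the anomaly $e^{3i\pi(r-2)/4r}$. This is a symbol whose leading term is an eighth root of unity. It affects none of our statements, and we omit it.

Let $\Gamma$ be a banded trivalent graph, with underlying oriented surface $F$. A coloring $c$ is admissible if at each vertex the colors satisfy the strict triangle inequalities and have an odd sum less than $2r$. It defines a skein $\Gamma(c)$ in $F\times[0,1]$. By \cite[Theorem 4.11]{BHMV},
\begin{equation}\label{norm}
\|\Gamma(c)\|^2=\eta^{\chi(F)}\prod_v|\vartheta_v|\Big/\prod_e[c_e],
\end{equation}
where $\vartheta_v$ is the evaluation of the theta graph with the three colors at $v$. The vectors $\varphi_c=\Gamma(c)/\|\Gamma(c)\|$ form an orthonormal basis of $V_r(\partial(F\times[0,1]))$. If $\Gamma$ is embedded in $M$, we write $Z_r(M,\Gamma,c)$ for the invariant of $M$ containing the normalized skein $\varphi_c$.

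The skein algebra of $\Sigma$ acts on $V_r(\Sigma)$. A simple closed curve $\gamma$ acts by $T^\gamma=-2\cos(\pi N_\gamma/r)$, where $N_\gamma$ is Hermitian with spectrum in $\{1,\dots,r-1\}$. The same curve colored by $c$ acts by
\begin{equation}\label{wilson}
(-1)^{c-1}\sin(\pi cN_\gamma/r)/\sin(\pi N_\gamma/r).
\end{equation}
Suppose that $\Sigma=\partial(F\times[0,1])$ and that $\Gamma$ is dual to $\cC$. Let $\bar\gamma$ and $\bar c$ be the classes in $H_1(F,\Z/2)$ of the projection of $\gamma$ and of $\sum(c_e-1)e$. Fix a quadratic refinement $q$ of the intersection form of $F$, with $q=0$ if $F$ is planar.

\begin{theo}[\cite{D16}]\label{curve}
For every multicurve $\gamma$,
\[
T^\gamma\varphi_c=(-1)^{\bar c\cdot\bar\gamma}\sum_kG^\gamma_k(c/r,1/r)\,\varphi_{c+k}.
\]
The sum is over a finite set, independent of $r$, of vectors $k\in\Upsilon$ congruent to $\bar\gamma$ modulo $2$. The $G_k^\gamma$ are analytic near $\mathring P\times\{0\}$. For a suitable origin of the angles and every simple closed curve $\gamma$,
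\[
(-1)^{q(\bar\gamma)}\sum_kG_k^\gamma(x,h)e^{ik\cdot\theta}=f_\gamma+\frac h{2i}\sum_e\frac{\partial^2f_\gamma}{\partial x_e\partial\theta_e}+O(h^2).
\]
\end{theo}

\subsection{Pants decompositions as charts}

A \emph{chart} is a pants decomposition $\cC$ together with a dual banded graph, a form $q$ and a section $s_\cC$. Put $\varepsilon(c)=(-1)^{q(\bar c)}$. The chart identifies $\varepsilon(c)\varphi_c$ with $\mathrm{Vol}(\T)^{-1/2}e^{ic\cdot\theta}$. These exponentials are sections of one flat line bundle on $\T$, with holonomy $\pm1$. A mapping class $f$ transports all these data to a chart $f\cC$, whose basis is the image of $(\varphi_c)$ under the quantum representation of $f$.

We view $U_\cC$ as an open subset of $T^*\T$. Let $\Psi(\cC)$ be the algebra of pseudodifferential operators with compact microsupport in $U_\cC$. Since $\varepsilon(c)\varepsilon(c+k)=(-1)^{q(\bar\gamma)+\bar c\cdot\bar\gamma}$, Theorem \ref{curve} says that \emph{over $U_\cC$ the operator $T^\gamma$ is pseudodifferential, with principal symbol $f_\gamma$ and zero subprincipal symbol}. This holds whether or not the graph is planar.

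A Lagrangian state in a chart is locally an integral $r^{d/2}\int_{\R^d}e^{ir\Phi(\theta,t)}a(\theta,t,r)\,dt$, where $a$ is a symbol and $\Phi$ generates a Lagrangian $\Lambda$. Then $e^{i\Phi}s_\cC$ is a flat section of $\cL$ over $\Lambda$, which we call the \emph{phase} of the state. In the same way, the phase of a Fourier integral operator is a lift of its canonical transformation to $\cL$. Phases compose when operators are composed or applied to states.

\subsection{Functions of curve operators}

Let $\mathcal X$ be the compact set of $\mathrm{SL}_2(\mathbb C)$ characters of $\pi_1\Sigma$ whose values on simple closed curves lie in $[-2,2]$. A \emph{cutoff} is an operator $\Xi=\chi(T^{\gamma_1},\dots,T^{\gamma_k})$, where the curves are disjoint and $\chi$ is smooth. Its \emph{support} is the preimage of $\operatorname{supp}\chi$ in $\mathcal X$. For example, a smooth function of the $N_{\gamma_j}/r$ with compact support in $(0,1)^k$ is a cutoff.

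\begin{lemma}\label{cutoff}
\begin{itemize}
\item[(a)] If $\Xi$ is a cutoff and $B\in\Psi(\cC)$, then $\Xi B\in\Psi(\cC)$. Its principal symbol is that of $B$ multiplied by $\chi(f_{\gamma_1},\dots,f_{\gamma_k})$. Its microsupport lies in that of $B$ and in the support of $\Xi$.
\item[(b)] A product of cutoffs whose supports have empty intersection is negligible.
\end{itemize}
\end{lemma}
\begin{proof}
A smooth function on a cube is approximated, with negligible error, by polynomials of degree at most $\sqrt r$. By Theorem \ref{curve}, such a polynomial in curve operators shifts the colors of any fixed pants decomposition by $O(\sqrt r)$.

(a) Suppose first that $k=1$. Let $0\le\Theta\le1$ be a smooth function of the $N_{C_e}/r$, compactly supported in $\mathring P$ and equal to $1$ near the projection of the microsupport of $B$. By the remark above, $\chi(T^\gamma)B$ and $\chi(\Theta T^\gamma\Theta)B$ differ by a negligible operator. As $\Theta T^\gamma\Theta$ is a self-adjoint element of $\Psi(\cC)$, the pseudodifferential functional calculus applies. At each order, the symbol and the remainder estimate involve finitely many derivatives of $\chi$. The case of several variables follows by expanding $\chi$ in a Fourier series. Each coefficient of the resulting symbol is a combination of derivatives of $\chi$ evaluated at $(f_{\gamma_j})$, which gives the statement on microsupports.

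(b) Consider the $C^*$-algebra of bounded sequences of operators modulo sequences tending to $0$. In it, the curve operators satisfy the skein relations at $-1$. They thus generate a commutative $C^*$-algebra, and by \cite{Bul} each of its characters is the evaluation at a point of $\mathcal X$. Hence the product $B=\Xi_1\cdots\Xi_l$ tends to $0$ in norm.

Choose cutoffs $\Xi_j'$ in the same curves as $\Xi_j$, with $\chi'_j=1$ near $\operatorname{supp}\chi_j$, whose supports still have empty intersection. Their product $B'$ also tends to $0$. Polynomial approximation of $\Xi_1,\dots,\Xi_{j-1}$ shows that each $(1-\Xi'_j)B$ is negligible. So $(1-B')B$ is negligible, and so is $B$.
\end{proof}

\section{Lagrangian states in $V_r(\Sigma)$}

\subsection{Quasimodes}

We need a form of the usual uniqueness of WKB solutions in which the equations are not assumed to commute.

\begin{lemma}\label{wkb}
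Let $\Lambda\subset T^*\R^k$ be a Lagrangian and $p\in\Lambda$. Let $Q_1,\dots,Q_k$ be pseudodifferential operators whose principal symbols are real, vanish on $\Lambda$, and have independent differentials at $p$. Suppose that $w_r$ is polynomially bounded in $L^2$ and that each $Q_jw_r$ is negligible microlocally near $p$.

Then, near $p$ and up to a negligible term, $w_r$ is the product of a polynomially bounded sequence of scalars and of a Lagrangian state on $\Lambda$ with elliptic symbol. If $\Lambda$ is analytic, the generating function can be taken analytic.
\end{lemma}
\begin{proof}
After a partial Fourier transform, $\Lambda$ is the graph of some $d\phi$. Multiplying by $e^{-ir\phi}$, we may assume that $\Lambda=\{\xi=0\}$ and $p=0$. We work near $p$, modulo negligible operators.

Each $\xi_j$ is a combination of the principal symbols. So the left ideal generated by the $Q_j$ contains operators $hD_j+hR_j$. Any function of $(\theta,\xi)$ is a function of $\theta$ plus a combination of the $\xi_j$. Dividing repeatedly and summing asymptotically, we find in the ideal operators $h(D_j-b_j(\theta,r))$, where the $b_j$ are symbols.

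Cut off $w_r$ microlocally near $p$. Since its microsupport lies in $\Lambda$, we get $(\partial_j-ib_j)w_r=O(r^{-\infty})$ for small $\theta$. Integration along rays gives
\[
w_r(\theta)=w_r(0)\exp\Big(i\int_0^1\theta\cdot b(t\theta,r)\,dt\Big)+O(r^{-\infty}).\qedhere
\]
\end{proof}

\subsection{Changes of charts}

Let $K_{\cC\cD}$ be the identity of $V_r(\Sigma)$, read from the chart $\cD$ to the chart $\cC$. Call a Fourier integral operator \emph{standard} if it is associated with the identity of $U_\cC\cap U_\cD$, if its phase is the identity of $\cL$, and if its principal symbol is locally the Liouville half-density times an eighth root of unity. These roots of unity absorb the Maslov factors. A composition of standard operators is standard.

\begin{proposition}\label{change}
There is a sequence $u_r$ with $|u_r|\to1$ such that $u_r^{-1}K_{\cC\cD}$ is standard, microlocally on $U_\cC\times U_\cD$. If $g\ge3$ and $\cD=f\cC$, one can take $u_r=1$.
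\end{proposition}
\begin{proof}
The kernel of $K=K_{\cC\cD}$ satisfies the equations $T^\gamma K=KT^\gamma$. Their principal symbols $f_\gamma(\rho)-f_\gamma(\rho')$ define the diagonal, and their differentials span its conormal bundle. So $K$ is negligible off the diagonal. By Lemma \ref{wkb}, near a point $(\rho,\rho)$ we have $K=u_rW$ with $W$ an elliptic Fourier integral operator. Changing $u_r$ by a factor $e^{irs}$, we may assume that the phase of $W$ is the identity.

If $B\in\Psi(\cE)$ is microsupported in $U_\cD$, Lemma \ref{cutoff}(a) shows that its range is concentrated over a compact subset of the open polytope of $\cD$. Hence the identity $K_{\cC\cE}=K_{\cC\cD}K_{\cD\cE}$ can be localized at any point common to the three charts. In particular $K^*K=1$ near $\rho$, so $u_r$ is bounded below and $W$ satisfies the same equations as $K$.

The subprincipal symbols vanish, so the transport equations say that the principal symbol of $W$ is invariant under the Hamiltonian fields of all the $f_\gamma$. These fields span the tangent space. The symbol is therefore a constant multiple of the Liouville half-density, and we may take $W$ standard. Then $K^*K=1$ gives $|u_r|\to1$.

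Let $u(\cC,\cD;\rho)$ be the class of $u_r$ in the multiplicative group of sequences, modulo symbols whose leading term is an eighth root of unity. It is locally constant in $\rho$, and
\[
u(\cC,\cD;\rho)=u(\cC,\cE;\rho)\,u(\cE,\cD;\rho).
\]
Choose $\cE$ without separating curves. By Lemma \ref{codim}, the sets $U_\cC\cap U_\cE$ and $U_\cE\cap U_\cD$ are connected, so the right-hand side is constant. By density of $U_\cE$, the class $u(\cC,\cD;\rho)$ does not depend on $\rho$. This proves the first statement.

By naturality, $u(f\cC,f\cD)=u(\cC,\cD)$. Thus $f\mapsto u(\cC,f\cC)$ is a homomorphism to an abelian group. It is trivial for $g\ge3$, because the mapping class group is then perfect \cite{Pow}.
\end{proof}

The next statement is used only for Theorem \ref{interior}.

\begin{proposition}\label{tame}
For any two charts one can take $u_r=ue^{irs}$, with constants $|u|=1$ and $s\in\R$.
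\end{proposition}
\begin{proof}
The property is transitive. To check it for a pair of charts, it suffices to write $K_{\cC\cD}$, near one point of the diagonal, as a Fourier integral operator whose generating function does not depend on $r$.

\emph{Diagonal moves.} Consider a change of $q$, a Dehn twist along some $C_e$, or a reversal of the cyclic order at a vertex. By the twist formulas of \cite{MV}, it multiplies the basis vectors by $\epsilon(c)e^{i\pi Q(c)/r}$. Here $Q$ is a real polynomial of degree at most $2$, and $\epsilon$ is periodic and independent of $r$. Expanding $\epsilon$ into characters writes $K_{\cC\cD}$ as a sum of Fourier integral operators of the required form, with disjoint graphs. So the property holds for these moves. Conjugates of a nonseparating Dehn twist generate the mapping class group, so it also holds for all pairs $(\cC,f\cC)$.

\emph{Flips.} Any two charts are related by the moves above and by flips of an edge $e$ inside $F$. The matrix of a flip is diagonal in the unchanged colors. Its entries are the values of a universal normalized $6j$-symbol $R_r$, a function of $c_e$, $c'_e$ and the four adjacent colors.

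First take the planar graph formed by a letter H inscribed in a circle, and flip the middle edge. The result is the same graph turned by a quarter turn, so the property holds for this flip. When $C_e$ and the four adjacent curves have trace $0$, a computation with unit quaternions shows that the new curve has trace $2\cos(2\theta_e+\mathrm{const})$. So for colors near $r/2$, the two fibers meet cleanly along two orbits of the twist flows of the unchanged curves. Stationary phase gives
\begin{equation}\label{sixj}
R_r=r^{-1/2}\big(e^{ir\Phi_+}a_++e^{ir\Phi_-}a_-\big)+O(r^{-\infty}).
\end{equation}
Here $\Phi_\pm$ and the elliptic symbols $a_\pm$ are functions of the colors divided by $r$. The derivatives $\partial\Phi_\pm/\partial x_e$ are distinct modulo $\pi$, since the two orbits are distinct.

Comparing the colors $c_e$ and $c_e+2$ shows that the two terms of \eqref{sixj} are linearly independent over symbols. So each of them is unchanged by a shift $k\in\Upsilon$ of the four colors on the circle. This gives $k\cdot\nabla\Phi_\pm\in2\pi\Z$ for these $k$, which form a primitive sublattice of $\Upsilon$. Subtracting from $\Phi_\pm$ a linear form in $2\pi\Upsilon^*$, we make it independent of those four variables. Then $a_\pm$ is independent of them too. Every admissible choice of the six colors near $r/2$ extends to this graph, so \eqref{sixj} is a formula for $R_r$ in its own six variables.

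For any other flip, insert \eqref{sixj} into the kernel of $K_{\cC\cD}$, cut off near $(\frac12,\dots,\frac12)\in\mathring P$, and apply Poisson summation. We get two Fourier integral operators of the required form. They are disjoint, because their values of $\theta_e$ differ modulo $\pi$.
\end{proof}

\subsection{Handlebody vectors}

\begin{proposition}\label{handle}
Let $g\ge3$, and let $v_H\in V_r(\Sigma)$ be the vector of an empty handlebody $H$. There is a polynomially bounded sequence $t_r$, independent of $H$, with the following property. In every chart $f\cC_0$, the vector $v_H$ is negligible away from $\Lambda_H$. Near each point of $\Lambda_H$ with dense image, it is $t_r$ times a Lagrangian state with phase $s_H$.
\end{proposition}
\begin{proof}
We have $\|v_H\|^2=\eta^{1-g}$. Let $b_1,\dots,b_g\in\pi_1\Sigma$ be a system of meridians of $H$. Represent $\gamma\in\pi_1\Sigma$ by a knot in a collar of $\Sigma$, and slide it over the $j$-th meridian disc. The difference of the two knots is a skein that annihilates $v_H$. Up to sign, its principal symbol is $\tr\rho(\gamma b_j)-\tr\rho(\gamma)$.

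For irreducible $\rho$, the matrices $\rho(\gamma)$ span $M_2(\mathbb C)$. So the common zero set of these symbols is $\Lambda_H$. At a point of $\Lambda_H$, their differentials on a cocycle $\xi$ are $\tr(\rho(\gamma)\xi(b_j))$. They all vanish exactly when every $\xi(b_j)$ is zero, that is, when $\xi$ is tangent to $\Lambda_H$. Lemma \ref{wkb} now gives the statement near each point, with a sequence that may depend on the point and on the chart.

Up to elliptic symbols and negligible terms, this sequence is locally constant on $\Lambda_H$. It is independent of the chart by Proposition \ref{change}. The tuples of $\su^g$ that generate a non-dense subgroup form a closed semi-algebraic set of dimension $g+2\le3g-2$. Hence the points of $\Lambda_H$ with dense image form a connected set, which the charts cover by Theorem \ref{cover}. One sequence therefore serves at all these points. It serves for all $H$, since the mapping class group acts transitively on handlebodies.
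\end{proof}

\section{Pairings of TQFT vectors}

\subsection{A formula for interior colorings}

Let $\cC$ and $\cD$ be two charts, with coordinates $(x,\theta)$ and $(y,\theta')$ and bases $(\varphi_\alpha)$ and $(\psi_\beta)$. After choosing local determinations of the angles, define $S$ on $U_\cC\cap U_\cD$ by
\[
e^{iS}=\langle e^{ix\cdot\theta}s_\cC,\,e^{iy\cdot\theta'}s_\cD\rangle,\qquad\text{so that}\qquad dS=\theta\cdot dx-\theta'\cdot dy .
\]
The two sections are flat along the fibers of $x$ and of $y$ respectively. The differences of the values of $S$ at intersection points are thus the holonomies that appear in \cite{D18}.

\begin{theo}\label{interior}
For a suitable normalization of $s_\cD$, there is a constant $u$ of modulus one such that the expansion \eqref{i3} holds. It is uniform for $(\alpha/r,\beta/r)$ in any compact set of interior values at which the two fibers are transverse. The integer $m(z)$ is locally constant and the $a_k$ are smooth. If $g\ge3$ and $\cD=f\cC$, one can take $s_\cD=fs_\cC$ and $u=1$.
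\end{theo}
\begin{proof}
Absorb the factor $e^{irs}$ of Proposition \ref{tame} in $s_\cD$. Then $\varepsilon(\alpha)\varepsilon(\beta)\langle\varphi_\alpha,\psi_\beta\rangle$ is a constant of modulus one times a Fourier coefficient of the kernel of a standard operator. The stationary points of this Fourier integral are the intersection points $z$. They are nondegenerate exactly when $(x,y)$ are local coordinates at $z$.

In these coordinates the generating function is $S$, and the Liouville half-density is
\[
|\det(\{x_e,y_f\})|^{-1/2}\,|dx\,dy|^{1/2}.
\]
Stationary phase gives \eqref{i3}, with prefactor $(2\pi/r)^{n/2}/\mathrm{Vol}(\T)=2^{2g-3}(2\pi r)^{-n/2}$. The last statement follows from Proposition \ref{change}.
\end{proof}

\subsection{Links with arbitrary colors}

\begin{definition}
An \emph{oscillatory integral} is a function $I(x,r)$ of $x\in[0,1]^m$, given as a finite sum of terms
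\[
r^{k}\int_{\R^d}e^{ir\Phi(x,t)}a(x,t,r)\,dt,\qquad k\in\tfrac12\Z .
\]
Here $a$ is a symbol supported in a fixed compact set, near which $\Phi$ is real and analytic. The \emph{critical values of $I$ at $x$} are the values of $\Phi$, modulo $2\pi$, at the points $(x,t)$ of these compact sets where $\partial_t\Phi=0$.
\end{definition}

By Taylor's formula, for fixed $b$ the function $I(x+b/r,r)$ is again an oscillatory integral with the same phases, up to a negligible term.

For a framed link $L\subset M$, put $J(c)=(-1)^{\sum(c_j-1)}Z_r(M,L,c)$.

\begin{theo}\label{links}
There is an oscillatory integral $I$ such that $J(c)=I(c/r,r)+O(r^{-\infty})$, uniformly for $c\in\{1,\dots,r-1\}^m$. Its critical values at any $x$ belong to $\cS(M,L,x)$.
\end{theo}

Extend $J$ to $\Z^m$ so that it is odd and $2r$-periodic in each variable, and write
\[
J(c)=\sum_{k\in(\Z/2r)^m}\hat J(k)e^{i\pi c\cdot k/r}.
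\]
For a symbol $\chi$ on $(\R/2\Z)^m$, let $J^\chi$ be the function with Fourier coefficients $\chi(k/r)\hat J(k)$. We first treat the frequencies that correspond to noncentral longitudes.

\begin{proposition}\label{core}
If $\chi$ is supported in a fixed compact set on which no coordinate is an integer, the conclusion of Theorem \ref{links} holds for $J^\chi$.
\end{proposition}
\begin{proof}
\emph{Step 1: a Heegaard splitting.} Choose a splitting $M=H'\cup_\Sigma-H$ of positive genus such that $L$ lies on $\Sigma$ with the surface framing. Put $N=(N_{L_j})$ and $x=c/r$. By \eqref{wilson}, $J^\chi(c)$ is a sum of $2^m$ terms. Up to changing the signs of some $x_j$, each of them has the form
\begin{equation}\label{term}
\langle\chi_1(N/r)\,e^{i\pi x\cdot N}v_{H'},v_H\rangle,
\end{equation}
where $\chi_1$ is a symbol with compact support in $(0,1)^m$.

\emph{Step 2: removing reducible representations.} Let $H_0=Y\times[0,1]$, where $Y$ is a pair of pants. Let $N^0$ be the triple of operators $N_\gamma$ of the curves of $\partial Y$ on $\partial H_0$. Choose a small ball in the interior of the corresponding polytope, all of whose points come from representations of $\pi_1Y$ with dense image. Let $\chi_0\ge0$ be a nonzero smooth function supported in this ball.

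The coefficients of $v_{H_0}$ in the eigenbasis of $N^0$ are invariants of normalized planar theta graphs in $S^3$. So \eqref{norm} gives
\[
\langle\chi_0(N^0/r)v_{H_0},v_{H_0}\rangle=\sum_{k_1+k_2+k_3\text{ odd}}\chi_0(k/r)\,\eta^3[k_1][k_2][k_3].
\]
By Poisson summation, this is $r^{3/2}$ times an elliptic symbol.

Take the connected sum of our splitting with $H_0\cup-H_0$, away from $L$ and from one copy of $Y$. We keep the notation $\Sigma,H,H'$, and now $g\ge3$. By the connected sum formula, \eqref{term} is, up to a power of $r$ and an elliptic symbol,
\begin{equation}\label{term2}
\langle\Xi\,e^{i\pi x\cdot N}v_{H'},v_H\rangle,\qquad\Xi=\chi_0(N^0/r)\chi_1(N/r).
\end{equation}
Let $\Xi'$ be a slightly larger cutoff of the same kind, with $\Xi\Xi'=\Xi$, and let $\mathcal Z\subset\mathcal X$ be its support. A point of $\mathcal Z$ is a real irreducible character, so it comes from $\su$ or from $\mathrm{SL}_2(\R)$ \cite{MS}. Its restriction to $\pi_1Y$ excludes the second case. Thus $\mathcal Z$ is a compact set of $\su$ representations with dense image. Near it, the functions $\ell_j=\arccos(\frac12\tr\rho(L_j))$ are analytic, and their flows preserve $\mathcal Z$.

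\emph{Step 3: cutting the propagator.} By Theorem \ref{cover} we can choose finitely many charts $\cC_i=f_i\cC_0$ and cutoffs $\Theta_i\in\Psi(\cC_i)$, diagonal in these charts, such that every point of $\mathcal Z$ lies outside the support of some $1-\Theta_i$. Put
\[
B_i=\Xi'(1-\Theta_1)\cdots(1-\Theta_{i-1})\Theta_i .
\]
By Lemma \ref{cutoff}, $B_i$ belongs to $\Psi(\cC_i)$ and is microsupported in $\mathcal Z$, and $\Xi'-\sum B_i$ is negligible. Fix a large integer $l$ and put $W=e^{i\pi x\cdot N/l}$. Since $\Xi W^l=\Xi(W\Xi')^l$, the quantity \eqref{term2} is, up to a negligible term, a finite sum of terms
\begin{equation}\label{chain}
\langle\Xi\,WB_{i_1}\,WB_{i_2}\cdots WB_{i_l}\,v_{H'},v_H\rangle .
\end{equation}

On the range of $\Xi'$ we have $W=e^{ir\hat\ell/l}$. Here $\hat\ell=\sum x_ja(T^{L_j})$, where $a$ is real, smooth, and equal to $\arccos(-\,\cdot/2)$ on a large compact subinterval of $(-2,2)$. By Lemma \ref{cutoff}(a), $\hat\ell$ is pseudodifferential in each chart, with principal symbol $\sum x_j\ell_j$ near $\mathcal Z$.

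For $l$ large, the flow of this function for times at most $1/l$ keeps the microsupport of $B_i$ in a compact subset of $U_{\cC_i}$, for all $x$ near $[-1,1]^m$. The WKB construction of the propagator and Duhamel's formula then show that $WB_i$ is a Fourier integral operator in the chart $\cC_i$, depending smoothly on $x$. Its generating function solves the Hamilton--Jacobi equation, so it is analytic in all variables. Its phase is parallel transport along the flow, multiplied by $e^{i\sum x_j\ell_j/l}$.

Between two factors of \eqref{chain} we change charts by Proposition \ref{change}, and at the two ends we use Proposition \ref{handle}. All the Lagrangians involved are analytic. Writing out the kernels, we see that \eqref{chain} is $|t_r|^2$ times an oscillatory integral, up to a negligible term.

The same decomposition applies to $\langle\chi_0(N^0/r)v_H,v_H\rangle$. There it only involves pairings of states with the same Lagrangian and the same phase, so this quantity is $|t_r|^2$ times a symbol. By Step 2, it is also a power of $r^{1/2}$ times an elliptic symbol. As $t_r$ is polynomially bounded, the first symbol is not negligible. Hence $|t_r|^2$ is a power of $r^{1/2}$ times an elliptic symbol, and \eqref{term2} is an oscillatory integral.

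\emph{Step 4: critical values.} A critical point of \eqref{chain} gives a point of $\Lambda_{H'}$ whose image under the time one flow of $\sum x_j\ell_j$ lies in $\Lambda_H$. By Section \ref{sec:cs}, the critical value is $\CS(\tilde A)+\sum x_j\ell_j$, where $\tilde A$ is the connection defined by the flow line.

The flow is a twist along the $L_j$ \cite{Gol}. So we can take $\tilde A$ flat outside tubes around the $L_j$, and equal to $\sigma(\ell_j\,d\lambda+\pi x_j\xi)$ on the $j$-th tube. Here $\xi$ is a $1$-form on the meridian disc, equal to $d\mu$ near its boundary. Its sign is forced by the fact that a flow line is a critical point of the action. The tube contributes $-\frac12x_j\ell_j$ to $\CS(\tilde A)$. Therefore the critical value is $S(A)$, where $A$ is the restriction of $\tilde A$ to the link exterior, which has type $x$.

Finally, the action is additive under connected sum. It vanishes on $H_0\cup-H_0$, whose representation space is connected. So the critical value belongs to $\cS(M,L,x)$.
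\end{proof}

\begin{proof}[Proof of Theorem \ref{links}]
Let $J'(c,c')$ be the function attached to the double $(M',L')$. Fuse the two strands that cross each of the $m$ spheres. For colors in $\{1,\dots,r-1\}$ this gives $J'(c,c')=\delta_{c,c'}J(c)/\prod_j\eta[c_j]$. For the odd periodic extensions we deduce, on all of $(\Z/2r)^{2m}$,
\begin{equation}\label{diag}
D(c,c'):=\delta_{c,c'}J(c)=(2r)^{-m/2}\prod_j\Big(\sin\frac{\pi c_j}r+\sin\frac{\pi c'_j}r\Big)J'(c,c').
\end{equation}

Choose a smooth $\chi_1\ge0$ on $\R/2\Z$ that vanishes exactly on a small neighborhood of the integers. Put
\[
\chi(u,u')=\prod_j\frac{\chi_1(u_j)\chi_1(u'_j)}{(\chi_1*\chi_1)(u_j+u'_j)},
\]
where the convolution uses the Haar probability measure. For every $s$, the mean of $u\mapsto\chi(u,s-u)$ is $1$. The coefficients $\hat D(k,k')=(2r)^{-m}\hat J(k+k')$ are polynomially bounded, and Riemann sums of smooth periodic functions have negligible error. Hence
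\[
D^\chi(c,c)=J(c)+O(r^{-\infty}).
\]

On the other hand, the sines in \eqref{diag} only shift frequencies by $\pm1$. So $r^{m/2}D^\chi$ is a finite combination, with coefficients smooth in $(c/r,c'/r)$, of functions $(J')^{\chi(\cdot+k/r)}$ with $k$ fixed. Proposition \ref{core} applies to each of them. We restrict to $c'=c$ and conclude by Lemma \ref{double}.
\end{proof}

\subsection{From graphs to links}

We replace a graph by the boundary of its band, with circles around the edges. Similar augmented links were used by van der Veen \cite{vdV}. To recover the graph, we have to divide by one $6j$-symbol at each vertex. Coloring the boundary by $d=\lfloor r/2\rfloor$ turns these symbols into nonzero products.

If $r$ is even, put $\phi(t)=\sin\pi t$ and $e(j)=[d]$. If $r$ is odd, put $\phi(t)=\tan(\pi t/2)$ and $e(j)=[d-j]$. For $0\le p<d$, set
\[
b(p)=\prod_{k=1}^p\frac{\phi((2k-1)/r)}{\phi(2k/r)}.
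\]

\begin{lemma}\label{tet}
Let $p_1,p_2,p_3\ge0$ be integers with $p_0=p_1+p_2+p_3<d$, and let $j_i=p_0-p_i$. Color three edges of a tetrahedron that meet at a vertex by the $2j_i+1$, and the other three by $d$. Its evaluation, divided by $\prod_v|\vartheta_v|^{1/2}$, equals $(-1)^{d-1+p_0}\tau$, where $\tau>0$ and
\[
\tau^2=\frac{b(p_1)b(p_2)b(p_3)}{[2p_0+1]\,b(p_0)}\cdot\frac{e(p_0)^2}{e(j_1)e(j_2)e(j_3)}.
\]
\end{lemma}
\begin{proof}
By the formula of \cite{MV}, the normalized evaluation is $(-1)^{d-1+p_0}\Delta R$, where $\Delta>0$ and
\[
\Delta^2=\frac1{[2p_0+1]!}\prod_{i=1}^3\frac{[2p_i]!\,[j_i]!^2\,[d-1-j_i]!}{[d+j_i]!},
\]
\[
R=\sum_k\frac{(-1)^k[d+p_0+k]!}{[d-1-p_0+k]!\prod_{i=1}^3[p_i+k]![p_i-k]!}.
\]
The case $a=1$ of Jackson's ${}_8\phi_7$ summation \cite[(II.22)]{GR} reads, with $s=p_1+\dots+p_4$,
\begin{equation}\label{jackson}
\sum_k(-1)^k\cos\frac{\pi k}r\,\frac{[s+k]![s-k]!}{\prod_{i=1}^4[p_i+k]![p_i-k]!}=\frac{[s]!\prod_{i=1}^4[s-p_i]!}{\prod_{i=1}^4[p_i]!\prod_{1\le i<i'\le4}[p_i+p_{i'}]!}.
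\end{equation}
We take $p_4=d$. As $s\le r-1$, no denominator vanishes and the right-hand side is positive.

In $R$, substitute $1/[d-1-p_0+k]!=[r-d+p_0-k]!/[r-1]!$. If $r=2d$, we have $[d+k]![d-k]!=[r-1]!\,[d]\cos(\pi k/r)$. If $r=2d+1$, we have $[d+k]![d-k]!=[r-1]!$, and symmetrizing in $k$ replaces the extra factor $[s+1-k]$ by $[s+1]\cos(\pi k/r)$. In both cases $R$ is $e(p_0)$ times \eqref{jackson}. The formula now follows from the identities
\[
[d-1-j]![d+j]!=\frac{[d]!^2}{e(j)},\qquad\frac{[2p]!\,[d]!^2}{[p]!^2[d+p]!^2}=\Big(2\sin\frac\pi r\Big)^{2p}b(p),
\]
which are checked by induction on $j$ and on $p$.
\end{proof}

Let $\Gamma$ be a banded trivalent graph with surface $F$. The multicurves carried by $F$ correspond to the semigroup $\Upsilon_+$ of vectors in $\mathbb N^E$ that satisfy the weak triangle inequalities and have even sum at each vertex. This semigroup is finitely generated, so $\Upsilon_+=\mathcal F+2\Upsilon_+$ for a finite subset $\mathcal F$, which we order. For an admissible coloring $c$, let $\nu=\nu(c)$ be the first element of $\mathcal F$ such that
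\[
c'=c-\nu=2j+(1,\dots,1)\qquad\text{with }j\in\Upsilon_+ .
\]
Then $c'$ is admissible. At each vertex $v$ it has the form of Lemma \ref{tet}, which gives a number $\tau_v$.

If $\Gamma\subset M$, consider in $F\times[0,1]\subset M$ the following four nested layers, from the inside out: the link $\partial F$, a circle $C_e$ around each edge, the multicurve $\nu$, and a second copy of the circles $C_e$. Perform $0$-surgery on all the circles to get a manifold $M_\nu$. Let $L_\nu\subset M_\nu$ consist of the outer surgery cores, the inner surgery cores, $\partial F$ and $\nu$, in this order. Let $J_\nu$ be its function $J$.

\begin{proposition}\label{reduce}
For every admissible $c$ we have $Z_r(M,\Gamma,c)=w_r(c)\,a\,J_\nu(c,c',d,2)$, where
\begin{equation}\label{weight}
w_r(c)=\pm\frac{\|\Gamma(c')\|}{\|\Gamma(c)\|}\,\frac{\prod_e[c_e][c'_e]^{1/2}}{\prod_v\tau_v}.
\end{equation}
For fixed $\nu$, the sign is $-1$ raised to an integral affine function of $d$ and of the $p_i$ at the vertices. The factor $a$ is a power of $r^{1/2}$ times an elliptic symbol in $c/r$.
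\end{proposition}
\begin{proof}
Let $\Pi_c$ be the orthogonal projector onto $\varphi_c$, and let $\partial F(d)$ be the link $\partial F$ colored by $d$. Fuse its two strands along each edge and collapse the triangle at each vertex. By \eqref{norm} and Lemma \ref{tet},
\[
\Pi_{c'}\,\partial F(d)=\pm\,\eta^{\chi(F)/2}\prod_e[c'_e]^{1/2}\prod_v\tau_v\cdot\varphi_{c'},
\]
with a sign of the stated form.

Next stack $\nu$ over $\Gamma(c')$, with its arcs pushed into the corners near each vertex. There are $c_e-1$ strands along the edge $e$, so $\Pi_c$ inserts the Jones--Wenzl idempotent on all of them. This idempotent absorbs the smaller one. It also absorbs each crossing of $\nu$ over the edge, at the cost of a factor $\zeta_r^{\pm2j_e}$. Thus
\[
\Pi_cT^\nu\Gamma(c')=e^{i\pi k\cdot j/r}\,\Gamma(c),
\]
where $k\in\Z^E$ depends only on $\nu$.

Finally, by \eqref{wilson} and the orthogonality of sines, inserting the projector onto $N_{C_e}=c_e$ amounts to doing surgery on $C_e$, coloring the core by $c_e$, and multiplying by $(-1)^{c_e-1}\eta[c_e]$. Applying these three formulas to $\Pi_cT^\nu\Pi_{c'}\,\partial F(d)$ gives the result.
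\end{proof}

\begin{lemma}\label{w}
There is a constant $C$ such that $r^{-C}\le|w_r(c)|\le r^C$ for all admissible $c$. Along a rational ray of admissible colorings, and for large $r$ in a residue class modulo a suitable integer, $\nu(c)$ is constant and $w_r(c)$ is a rational power of $r$ times an elliptic symbol.
\end{lemma}
\begin{proof}
Since $c-c'$ is bounded, $|w_r(c)|$ is a product of a bounded number of factors $[k]^{\pm1/2}$ with $0<k<r$, and $b(p)^{\pm1/2}$ with $0\le2p\le r-2$.

Write $\phi(t)=t(1-t)^{\pm1}e^{\psi(t)}$, with $\psi$ smooth on $[0,1]$, and put $G(z)=\Gamma(z+\frac12)/\Gamma(z)$, where $\Gamma$ now denotes Euler's function. Then
\[
b(p)=\frac1{\sqrt\pi\,G(p+\frac12)}\Big(\frac{G(r/2)}{G(r/2-p)}\Big)^{\pm1}\exp\sum_{k=1}^p\Big(\psi\Big(\frac{2k-1}r\Big)-\psi\Big(\frac{2k}r\Big)\Big).
\]
By the Euler--Maclaurin formula, the last factor is an elliptic symbol in $p/r$. Stirling's formula gives the bounds.

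The element $\nu(c)$ is defined by congruences and linear inequalities, so it is eventually periodic along a ray. So is the sign in \eqref{weight}. On a residue class, all the arguments $k$ and $p$ are affine functions of $r$. Each argument of $G$ is then constant or grows linearly, and Stirling's expansion gives the second statement.
\end{proof}

\subsection{A formula for all colorings}

For $x\in[0,1]^E$, let $\mathcal R(x)$ be the set of representations $\pi_1(M\setminus\Gamma)\to\su$ for which the meridian of each edge $e$ has trace $2\cos\pi x_e$. For a pairing, its set of conjugacy classes is the intersection of the two fibers in $\cM(\Sigma)$.

The exterior of $L_\nu$ contains that of $\Gamma$, and the meridians of the outer cores are the meridians of the edges. So a flat connection of type $(x,x,\frac12,0)$ on the exterior of $L_\nu$ extends an element of $\mathcal R(x)$. We write $\cS(x)$ for the set of actions of these extensions, as $\nu$ runs over $\mathcal F$.

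\begin{theo}\label{main}
Let $\Gamma$ be a banded trivalent graph in a closed oriented 3-manifold $M$. There are oscillatory integrals $I_{\nu,\epsilon}$, indexed by $\mathcal F\times\Z/2$, such that
\[
Z_r(M,\Gamma,c)=w_r(c)\,I_{\nu(c),\,r\bmod2}(c/r,r)+O(r^{-\infty}),
\]
uniformly over all admissible colorings $c$. Here $w_r(c)$ is given by \eqref{weight}, and the critical values of $I_{\nu,\epsilon}$ at any $x$ belong to $\cS(x)$. In particular this applies to the pairings $\langle\varphi_\alpha,\psi_\beta\rangle$ of any two pants decompositions.
\end{theo}
\begin{proof}
Apply Theorem \ref{links} to $L_\nu$, and put $x=c/r$. The vector $(c,c',d,2)/r$ differs from $(x,x,\frac12,0)$ by $1/r$ times a vector that depends only on $\nu$ and on the parity of $r$. Hence $aJ_\nu(c,c',d,2)$ is, up to a negligible term, an oscillatory integral in $x$ with critical values in $\cS(x)$. We conclude by Proposition \ref{reduce}. The error stays negligible after multiplication by $w_r(c)$, by Lemma \ref{w}.
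\end{proof}

\begin{theo}\label{rays}
Let $\Gamma\subset M$ be as above.
\begin{itemize}
\item[(a)] If $\mathcal R(x)$ is empty, then $Z_r(M,\Gamma,c)=O(r^{-\infty})$, uniformly for $c/r$ near $x$.
\item[(b)] Let $x,b\in\mathbb Q^E$, and let $r$ tend to infinity through the levels for which $rx+b$ is admissible. There is an integer $N_0$ such that the expansion \eqref{i2} holds on each residue class modulo $N_0$, with $S$ running over a finite subset of $\cS(x)$.
\end{itemize}
\end{theo}
\begin{proof}
In case (a), the phases have no critical point on the supports of the amplitudes, at $x$ and hence near $x$. We integrate by parts and use the bound on $w_r(c)$.

For (b), we use the following theorem \cite[Chapters 6--7]{AGV}. Let $\Phi$ be real analytic near a critical point $t_0\in\R^d$, and let $a$ be smooth and supported close to $t_0$. Then $e^{-ir\Phi(t_0)}\int e^{ir\Phi}a\,dt$ has an asymptotic expansion in the functions $r^{-s}(\log r)^l$, with $l\le d$. The exponents $s\ge0$ lie in finitely many rational arithmetic progressions that do not depend on $a$.

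Absorb the shift $b/r$ in the amplitudes of Theorem \ref{main}. Use a finite partition of unity, and apply this theorem to each coefficient of each amplitude. Multiplying by the expansion of $w_r(rx+b)$ given by Lemma \ref{w}, we obtain \eqref{i2}.
\end{proof}

\end{document}
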